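# Large deviations of the largest eigenvalue of random matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the upper tail large deviations of the largest eigenvalue of a symmetric random matrix with independent sub-Gaussian entries, whenever the effective number $t$ of non-zero entries in a row is much larger than $\log n$. The variance profile, the sparsity pattern and the laws of the entries are arbitrary, and any bounded diagonal matrix may be added. The speed is $t$. The rate is given by a single variational formula, in which heavy cliques, vertices of high degree and a delocalised Gaussian mechanism are combined. The formula covers dense, band and sparse matrices and all their mixtures. As an application we compute the rate explicitly for the centred adjacency matrix of any sparse supercritical random graph with independent edges.

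## 1. Introduction and main results

### 1.1. Setup and main results

Two separate theories describe how the largest eigenvalue of a light-tailed random matrix leaves the bulk. For dense matrices the top eigenvector may stay delocalised, its entropy enters the rate, and the main tool is the spherical integral [GH, AGH, CDG, DGH]. For sparse Wigner matrices, Augeri and Basak [AB] showed that the top eigenvector localises, either on a vertex of high degree or on a clique of heavy edges. Both theories rely on a mean-field geometry. In this paper we obtain one formula for both regimes, with no assumption on the geometry.

**Definition 1.1** (The model). Let $X=A+W$ be an $n\times n$ real symmetric matrix, where $A$ is deterministic and diagonal and the $(W_{ij})_{i\le j}$ are independent and centred. Set $s_{ij}=\mathbb EW_{ij}^2$ and $\Sigma=(s_{ij})$. Let $\lambda_X$ be the largest eigenvalue of $X$ and $r_n=\mathbb E\lambda_X$.

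**Assumption 1.2** (Sub-Gaussian entries at scale $t$). There are a constant $K\geq1$ and a sequence $t=t_n\gg\log n$ such that $\|A\|\le K$ and
$$p_{ij}:=\mathbb E\big[tW_{ij}^2e^{tW_{ij}^2}\big]\quad\text{satisfies}\quad \max_{i,j}p_{ij}\le K,\qquad \max_i\sum_jp_{ij}\le Kt .$$

For example, let $W_{ij}=G_{ij}B_{ij}/\sqrt d$. Here the $G_{ij}$ are centred and uniformly sub-Gaussian, and the $B_{ij}$ are independent Bernoulli$(P_{ij})$ variables with $\sum_jP_{ij}\le d$ and $d\gg\log n$. The assumption then holds with $t$ a small multiple of $d$. Wigner matrices, band matrices in any dimension, the model of [AB] and weighted percolation on any graph are of this form.

For $x$ above $r_n$ we let $m=m(x)\in(0,\infty)^n$ be the smallest positive solution of the quadratic vector equation (see [AEK])
$$\frac1{m_i}=x-A_{ii}-\sum_js_{ij}m_j ,\qquad i\in[n]. \tag{1.1}$$
Its existence is part of Proposition 3.1.

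**Definition 1.3** (Rate function). Let $v\in\mathbb R^n$ have support $S$ and let $R\subset[n]\setminus S$. Set
$$T_{v,R}=\langle v,Xv\rangle+\sum_{j\notin S\cup R}m_j(Xv)_j^2 ,$$
which is a sum of independent random variables. For $j\in R$ set
$$Y_j=(Xv)_j\mathbf 1\{|(Xv)_j|\le t^{-1/3}\|v\|\},\qquad h_{v,j}(u)=\sup_{\theta\ge0}\big\{\theta u-\log\mathbb Ee^{\theta Y_j^2}\big\}.$$
A *configuration* consists of $v$, $R$, a number $\kappa$ and vectors $y,a,b\in[0,\infty)^R$. Put $q_j=a_j^2+b_j$. The configuration is *$N$-admissible* if
$$|S|\le t^{4/5},\qquad |R|\le Nt,\qquad \max_jq_j\le t^{-2/3},\qquad \|v\|^2+\sum_jq_j=1 .$$
With it we associate
$$\mathcal C=-\log\mathbb P(T_{v,R}\ge\kappa)+\sum_{j\in R}h_{v,j}(y_j^2),$$
$$\Psi(z)=\frac z2\Big(x\|v\|^2-\kappa-2\langle a,y\rangle+\sum_{j\in R}\frac{q_j}{m_j}\Big)-\frac12\sum_{j\in R}\log\Big(1+\frac{zb_j}{m_j}\Big)-\frac{z^2}4\langle q,\Sigma q\rangle .$$
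Finally, let
$$I_N(x)=\inf\Big\{\mathcal C+\sup_{z\ge0}\Psi(z)\Big\},$$
where the infimum runs over all $N$-admissible configurations.

The following is our main result.

**Theorem 1.4** (General case). *Let Assumption 1.2 hold and fix $\delta,L>0$. There is $N_0=N_0(K,\delta,L)$ such that for every $N\ge N_0$, all large $n$ and all $x\in[r_n+\delta,1/\delta]$,*
$$\mathbb P(\lambda_X\ge x+\delta)\le\exp\big(-\min(I_N(x),Lt)+\delta t\big), \tag{1.2}$$
$$\mathbb P(\lambda_X\ge x-\delta)\ge\exp\big(-I_N(x)-\delta t\big)\qquad\text{if } I_N(x)\le Lt. \tag{1.3}$$

The formula depends on $n$ because we assume no convergence of the profile or of the laws. Suppose that $I_N/t$ converges to a finite function $I$ as $n\to\infty$ and then $N\to\infty$. Then $t^{-1}\log\mathbb P(\lambda_X\ge x)\to-I(x)$ at every continuity point $x>\limsup r_n$.

**Remark 1.5.**

(i) The vector $v$ is the localised part of the top eigenvector, and $\mathcal C$ is the price of altering the rows in $S$. On $R$ the eigenvector is delocalised. There it has a component of amplitude $a$ aligned with $Xv$, and an independent component of variance $b$. The logarithm in $\Psi$ accounts for the entropy of the latter.

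(ii) Apart from the rows in $S$, the entries enter the formula only through their variances. All non-universality is therefore carried by at most $t^{4/5}$ rows.

(iii) For $A=0$ and $s_{ij}=1/n$, the configuration $v=a=0$, $\kappa=0$, $b_j=1/n$ gives $\sup\Psi=\frac n2\int_2^x\sqrt{u^2-4}\,du$. This is the GOE rate of [BDG]. Taking $R=\emptyset$ with $v$ a coordinate vector gives the high degree scenario of [AB]. Taking $R=\emptyset$ with $v$ flat on a small set gives their clique scenario.

(iv) The theorem concerns the upper tail and a diagonal mean. When $t\asymp\log n$, the choice of the location of $S$ affects the rate, and we do not treat that regime.

In the sparse regime the delocalised mechanism disappears.

**Theorem 1.6** (Sparse case). *Assume in addition that $t\max s_{ij}\to0$. Let $\pi(u)$ be the supremum of $\mathbb P(T_{v,\emptyset}\ge u)$ over unit vectors $v$ with at most $t^{4/5}$ non-zero coordinates. For $\delta,L,x$ as above and $n$ large,*
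$$\mathbb P(\lambda_X\ge x+\delta)\le e^{\delta t}\pi(x+\delta/4)+e^{-Lt}.$$
*If $\pi(x)\ge e^{-Lt}$, then also $\mathbb P(\lambda_X\ge x-\delta)\ge e^{-\delta t}\pi(x)$.*

For random graphs the optimisation can be carried out.

**Theorem 1.7** (Centred adjacency matrices). *Let $\mathrm{Adj}$ be the adjacency matrix of a random graph on $[n]$ with independent edges of probabilities $P_{ij}$. Assume that $\max P_{ij}\to0$ and $d:=\max_i\sum_jP_{ij}\gg\log n$. Let $X=(\mathrm{Adj}-\mathbb E\,\mathrm{Adj})/\sqrt d$, and set*
$$\mathcal L_i(\theta)=\frac1d\sum_jP_{ij}(e^{\theta m_j}-1),\qquad \mathcal I(x)=\min_i\sup_{\theta\ge0}\{\theta x-\mathcal L_i(\theta)\}.$$
*Then (1.2) and (1.3) hold with $t=d$ and with $d\,\mathcal I(x)$ in place of $I_N(x)$. If all expected degrees equal $d$, then for every $x>2$,*
$$\lim_{n\to\infty}\frac1d\log\mathbb P(\lambda_X\ge x)=-h\Big(\frac{x}{m_{\rm sc}(x)}\Big),$$
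*where $h(u)=u\log u-u+1$ and $m_{\rm sc}(x)=(x-\sqrt{x^2-4})/2$.*

Thus the rate found in [AB] for the Erdős–Rényi graph holds for sparse percolation on every regular graph, whatever its geometry.

### 1.2. Background and related works

The large deviations of the top GOE eigenvalue were obtained in [BDG], and the case of entries with tails heavier than Gaussian in [Aug16]. Guionnet and Husson [GH] introduced tilting by spherical integrals to treat sharp sub-Gaussian Wigner matrices. The method was extended to diagonal deformations in [McK] and to continuous or piecewise constant variance profiles in [Hus, DGH], again for sharp sub-Gaussian entries. Wigner matrices with more general sub-Gaussian entries were studied in [AGH, CDG]. All these light-tailed results are at speed $n$.

For sparse Wigner matrices, [GN, GHN] treat bounded mean degree. The paper [AB] treats $\log n\ll np\ll n$, with identically distributed off-diagonal entries whose log-Laplace transform is asymptotically quadratic and whose two tails are suitably ordered. The empirical spectral measure in that regime is studied in [Aug24].

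*Ideas taken from earlier work.* We follow [AB] in splitting the top eigenvector and in using improved concentration along its flat part. Our Gaussian integrals play the role of the spherical integrals of [GH]. An $n$-dependent rate function and the selection of the tilt by continuity appear in [CDG], and the optimisation over the profile of the eigenvector appears in [DGH]. Lemma 4.2 is a variant of Panchenko's symmetrisation [Pan]. Lemma 5.1 uses fingerprints in the spirit of [KW]. The pigeonhole argument in Proposition 5.2 is modelled on the strong regularity lemma [AFKS].

The main new step is Proposition 5.2. For an arbitrary geometry, it reduces the problem to $O(t)$ rows at a negligible entropy cost.

### 1.3. Notational conventions

We fix $\delta$ and $x\in[r_n+\delta,1/\delta]$. The constants $c,C>0$ depend only on $K$ and $\delta$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on every parameter that is fixed as $n\to\infty$, and they are uniform in everything else. We write w.h.p. for "with probability $1-o(1)$", and $o_{\mathbb P}(1)$ for convergence to zero in probability.

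Products and powers of vectors are taken coordinatewise, and $M=\operatorname{diag}(m)$. For $J\subset[n]$, $W_J$ is the principal submatrix on $J$. For a symmetric set $E\subset[n]^2$, $W^E$ is $W$ with the entries outside $E$ replaced by zero. Relative entropy is denoted by $H(\cdot|\cdot)$. We use the standard bound
$$Q(\mathcal E)\log(1/\mathbb P(\mathcal E))\le H(Q|\mathbb P)+1. \tag{1.4}$$

*Organisation.* Section 2 outlines the argument and Section 3 proves the lower bound. Sections 4 to 6 prove the upper bound. Section 7 treats sparse matrices, and Section 8 proves the isotropic law used throughout.

## 2. Outline of the proof

### 2.1. The lower bound

We first tilt the rows in $S$, at cost $\mathcal C$. We then sample a Gaussian vector $\phi$ on $R$, whose law depends on $z$, and tilt the block $W_R$ by $\exp(\frac12\langle\phi,W_R\phi\rangle)$.

As long as no eigenvalue has crossed $x$, a convergent Gaussian integral bounds the cost of this second tilt by $\Psi(z)$. On the other hand, an eigenvalue has reached $x$ as soon as $\Psi'(z)\le0$. We stop just before the first crossing.

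### 2.2. The upper bound

Entries along which the top eigenvector is flat cannot contribute at speed $t$. By sampling a bounded number of vertices from the eigenvector, we show that the remaining entries lie essentially in $O(t)$ rows. These rows can be chosen from a deterministic family of size $e^{\varepsilon t}$.

The rest of the matrix is then replaced by the self-energy coming from (1.1). Finally, we bound from below the relative entropy of the conditioned block by observing the eigenvector through a Gaussian channel.

## 3. Large deviation lower bound

### 3.1. Typical behaviour

For $J\subset[n]$ let
$$D_J=\operatorname{diag}\Big(\frac1{m_i}+\sum_{j\in J}s_{ij}m_j\Big)_{i\in J}-W_J .$$
By (1.1),
$$x-X_J=D_J+\operatorname{diag}\Big(\sum_{j\notin J}s_{ij}m_j\Big)_{i\in J}. \tag{3.1}$$
For a quadratic form $\mathcal Q$ on $\mathbb R\times\mathbb R^J$ and a positive definite matrix $D$, set
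$$\mu(\mathcal Q,D)=\max\Big(0,\ \sup_{(\sigma,w)\neq0}\frac{\mathcal Q(\sigma,w)}{\sigma^2+\langle w,Dw\rangle}\Big).$$

**Proposition 3.1.** *For $n$ large the following hold.*

*(a) Equation (1.1) has a smallest positive solution. It satisfies $c\le m_i\le C$ and $\|M\Sigma M\|\le1-c$.*

*(b) For each $J$, w.h.p. the spectrum of $D_J$ lies in $[c,C]$. For deterministic unit vectors $f,f'\in\mathbb R^J$ we have $\langle f,D_J^{-1}f'\rangle=\langle f,Mf'\rangle+o_{\mathbb P}(1)$.*

*(c) If $\mathcal Q$ is deterministic with Hilbert–Schmidt norm $O(1)$, then $\mu(\mathcal Q,D_J)=\mu(\mathcal Q,M^{-1})+o_{\mathbb P}(1)$.*

*(d) If $|R|=O(t)$, then $\log\det D_R=\ell_R+o_{\mathbb P}(t)$, where*
$$\ell_R=-\sum_{j\in R}\log m_j+\tfrac12\langle m,\Sigma_Rm\rangle.$$

**Lemma 3.2** (Exponential tightness). *For each $L$ there is $C_L$ such that $\mathbb P(\|X\|>C_L)\le e^{-Lt}$ for $n$ large.*

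These results are proved in Sections 8 and 4 respectively, independently of the present section.

Assumption 1.2 gives
$$s_{ij}\le K/t,\qquad \sum_js_{ij}\le K,\qquad \mathbb Ee^{tW_{ij}^2}\le1+K,\qquad \mathbb E|W_{ij}|^k\le C_kp_{ij}t^{-k/2}\quad(k\ge2).$$
Hence $|\log\mathbb Ee^{\lambda W_{ij}}-s_{ij}\lambda^2/2|\le C|\lambda|^3t^{-3/2}$ for all real $\lambda$. Summing over the entries, the function $\Lambda(\phi)=\log\mathbb E\exp(\frac12\langle\phi,W\phi\rangle)$ satisfies
$$\big|\Lambda(\phi)-\tfrac14\langle\phi^2,\Sigma\phi^2\rangle\big|\le C\big(t^{-3/2}\|\phi\|_3^6+t^{-1}\|\phi\|_4^4\big). \tag{3.2}$$

### 3.2. Tilting the rows in $S$

Fix $N$, $L$ and a small $\varepsilon>0$. Take an admissible configuration with $\mathcal C+\sup\Psi\le I_N(x)+1\le Lt+1$. Both terms on the left are non-negative. If $v\neq0$ put $\hat v=v/\|v\|$, and otherwise put $\hat v=0$.

The rows in $S$ split into independent blocks. One is $(W_{ij})_{i\in S,j\notin R}$, which determines $T_{v,R}$. The others are the vectors $(W_{ij})_{i\in S}$, for $j\in R$.

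Define a law $Q$ under which these blocks remain independent. The first block is conditioned on $T_{v,R}\ge\kappa$. The block $j$ is given the law of least relative entropy subject to $\mathbb E_QY_j^2\ge y_j^2$. That entropy equals $h_{v,j}(y_j^2)$, so $H(Q|\mathbb P)=\mathcal C$. From now on we replace $y_j$ by $(\mathbb E_QY_j^2)^{1/2}$, which can only decrease $\Psi$.

Put $\alpha_j=a_jY_j/y_j$ if $0<a_j\le t^{1/30}y_j$. Otherwise put $\alpha_j=\pm a_j$, with the sign of $(Xv)_j$. The $\alpha_j$ are independent under $Q$, with $|\alpha_j|\le t^{-3/10}$ and $\mathbb E_Q\alpha_j^2=a_j^2$. The indices of the second kind contribute at most $t^{-1/30}$ to $\langle a,y\rangle$.

Let $\tilde q=\alpha^2+b$. We have $\sum_j\operatorname{Var}\alpha_j^2\le t^{-3/5}$ and $\sum_j\operatorname{Var}(\alpha_jY_j)\le t^{-2/3}$, and the entries of $t\Sigma$ are bounded. By Chebyshev's inequality, with $Q$-probability $1-o(1)$,
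$$\begin{gathered}\langle Xv,\alpha\rangle\ge\langle a,y\rangle-o(1),\qquad \sum_j\tilde q_j=\sum_jq_j+o(1),\\ \sum_j\frac{\tilde q_j}{m_j}=\sum_j\frac{q_j}{m_j}+o(1),\qquad t\langle\tilde q,\Sigma\tilde q\rangle=t\langle q,\Sigma q\rangle+o(1).\end{gathered} \tag{3.3}$$

By Lemma 3.2 and (1.4), there is a constant $C'=C'(K,L,\varepsilon)$ with $Q(\|X\hat v\|>C')\le\varepsilon/2$. Let $\mathcal G$ be the event that (3.3) holds, $T_{v,R}\ge\kappa$ and $\|X\hat v\|\le C'$. By (1.4),
$$\mathbb P(\mathcal G)\ge\exp\big(-(\mathcal C+1)/(1-\varepsilon)\big).$$
Since $\varepsilon$ is arbitrary, (1.3) follows from the next lemma.

### 3.3. Planting a Gaussian field on $R$

**Lemma 3.3.** *On $\mathcal G$, the conditional probability of $\{\lambda_X\ge x-C\varepsilon\}$ given the rows in $S$ is at least $\exp(-\sup\Psi-o(t))$.*

*Proof.* Fix the rows in $S$. Put $\hat y=(X\hat v)_R$ and $\chi=x-T_{\hat v,R}$. If $v=0$, put instead $\chi=1$ and take $\sigma=0$ throughout.

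Let $\tilde\Psi$ be $\Psi$ with $\kappa$, $\langle a,y\rangle$ and $q$ replaced by $T_{v,R}$, $\langle Xv,\alpha\rangle$ and $\tilde q$. For any fixed $Z$, (3.3) gives $\tilde\Psi'\le\Psi'+o(1)$ and $\tilde\Psi\le\Psi+o(t)$ on $[0,Zt]$.

For $z\in[0,Zt]$ and a standard Gaussian vector $g\in\mathbb R^R$, set
$$\tau=m+zb,\qquad \phi=\sqrt z\,\alpha+\sqrt\tau\,g,\qquad \sigma_z=\sqrt z\,\|v\|,\qquad \Delta_\phi=(s_{jk}\phi_j\phi_k)_{j,k\in R}.$$
Since $\|\tau\|_\infty=O(t^{1/3})$, w.h.p.
$$\|\phi\|^2=O(t),\qquad\|\phi\|_\infty=O(t^{1/5}),\qquad\|\Delta_\phi\|_{\rm HS}=O(1). \tag{3.4}$$
Define
$$\mathcal Q_\phi(\sigma,w)=(1-\chi)\sigma^2+2\sigma\langle\hat y,w\rangle+\langle w,\Delta_\phi w\rangle,\qquad \mu(\phi)=\mu(\mathcal Q_\phi,M^{-1}).$$
We have $\|\Delta_\phi-\Delta_{\phi'}\|\le Kt^{-1}(\|\phi\|+\|\phi'\|)\|\phi-\phi'\|$. The Gaussian Poincaré inequality therefore gives $\operatorname{Var}\mu(\phi)=o(1)$. The mean $\bar\mu(z)=\mathbb E\mu(\phi)$ is continuous in $z$.

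*Step 1: choice of $z$.* Test $\mathcal Q_\phi$ on $\sigma=\sigma_z$ and $w=\sqrt z\,\alpha+zb\,\tau^{-1/2}g$. Let $\mathcal D=\sigma_z^2+\langle w,M^{-1}w\rangle$. We have $\mathbb Ew_j\phi_j=z\tilde q_j$ and $\mathbb Ew_j^2=z\alpha_j^2+z^2b_j^2/\tau_j$, whence
$$\mathbb E[\mathcal Q_\phi(\sigma_z,w)-\mathcal D]\ge-2z\tilde\Psi'(z).$$
For $z\ge t$, the Cauchy–Schwarz inequality gives $z\sum b_j^2/\tau_j\ge(\sum b_j)^2/(CN+1)$. Hence $\mathbb E\mathcal D\ge c_Nz$, where $c_N>0$ does not depend on $Z$. Since $\mathcal Q_\phi(\sigma_z,w)\le\mu(\phi)\mathcal D$ and $\mathbb E\mathcal D^2=O(t^2)$,
$$(\bar\mu(z)-1)\,\mathbb E\mathcal D\ge-2z\Psi'(z)-o(t).$$

Choose $Z=Z(K,\delta,N,L,\varepsilon)$ large. Then some $z_1\in[t,Zt]$ has $\Psi'(z_1)\le\varepsilon c_N/4$. Indeed, otherwise the bound $\Psi'\ge\Psi'(t)-C$ on $[0,t]$ would give
$$\Psi(Zt)\ge-Ct+\varepsilon c_N(Z-1)t/4>Lt+1.$$
It follows that $\bar\mu(z_1)\ge1-\varepsilon$. From now on, $z$ is the first point of $[0,z_1]$ at which $\bar\mu\ge1-\varepsilon$. Thus either $z=0$ or $\bar\mu(z)=1-\varepsilon$.

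*Step 2: the planted matrix.* Given $\phi$, tilt the minor on $J=[n]\setminus S$ by $\exp(\frac12\langle\phi,W_R\phi\rangle-\Lambda(\phi))$. Its entries remain independent, and only those of $W_R$ change. Under (3.4), each of them is tilted with a parameter $\lambda=O(t^{2/5})$.

Couple each tilted entry maximally with an untilted copy $W'_{jk}$. For $l=2,4$ we then have $\mathbb E|W_{jk}-W'_{jk}|^l=O(t^{-l/2-1/10})$. The tilted mean is $s_{jk}\lambda+O(\lambda^2t^{-3/2})$, so $\|\mathbb E[W_R|\phi]-\Delta_\phi\|=o(1)$.

Latała's inequality [Lat] states that a symmetric matrix $F$ with independent centred entries satisfies
$$\mathbb E\|F\|\le C\max_j\Big(\sum_k\mathbb EF_{jk}^2\Big)^{1/2}+C\Big(\sum_{j,k}\mathbb EF_{jk}^4\Big)^{1/4}.$$
As $|R|\le Nt$, we obtain
$$\|W_R-W_R'-\Delta_\phi\|=o_{\mathbb P}(1). \tag{3.5}$$
Let $D'_R$ and $D'_J$ be $D_R$ and $D_J$ with $W'_R$ in place of $W_R$. Proposition 3.1 applies to them conditionally on $\phi$.

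*Step 3: the planted matrix has an outlier.* W.h.p. $\mu(\phi)\ge1-2\varepsilon$. Take a maximiser $(\sigma,w)$, and extend $w$ to $J$ by $w_j=\sigma m_j(X\hat v)_j$ for $j\notin R$. Consider on $\mathbb R\times\mathbb R^J$ the form
$$\mathcal Q'(\sigma,w)=(1-x+\langle\hat v,X\hat v\rangle)\sigma^2+2\sigma\langle X\hat v,w\rangle+\langle w_R,\Delta_\phi w_R\rangle .$$
Passing from $\mathcal Q_\phi$ to $\mathcal Q'$ in this way adds the same non-negative quantity $\sigma^2\sum_{j\in J\setminus R}m_j(X\hat v)_j^2$ to the numerator and to the denominator of the ratio. Hence $\mu(\mathcal Q',M^{-1})\ge1-2\varepsilon$.

By Proposition 3.1(c), w.h.p. there is $(\sigma,w)$ with $\sigma^2+\langle w,D'_Jw\rangle=1$ and $\mathcal Q'(\sigma,w)\ge1-3\varepsilon$. The diagonal term in (3.1) is $O(|S|/t)=o(1)$. Together with (3.5), this shows that $u=\sigma\hat v+w$ satisfies $\langle u,(X-x)u\rangle\ge-4\varepsilon$. Also $\|u\|^2\ge c$. Thus the event $\mathcal A=\{\lambda_X\ge x-C\varepsilon\}$ holds w.h.p.

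*Step 4: the Gaussian integral converges.* Let $\mathcal B$ be the event, depending on $W_R$, that $D_R>0$, that $\log\det D_R\ge\ell_R-o(t)$, and that
$$\chi\sigma_z^2-2\sigma_z\langle\hat y,w\rangle+\langle w,D_Rw\rangle\ge0\quad\text{for all }w\in\mathbb R^R. \tag{3.6}$$
We claim that $\mathcal B$ holds w.h.p.

Suppose that $z>0$. Then $\mu(\mathcal Q_\phi,D'_R)\le1-\varepsilon/2$ w.h.p. By (3.5), this gives (3.6) and $D_R\ge c\varepsilon$.

Suppose that $z=0$. Then $\sigma_z=0$ and
$$M^{1/2}\Delta_\phi M^{1/2}=\operatorname{diag}(g)\,(M\Sigma M)_R\operatorname{diag}(g).$$
For fixed $l$, the expected trace of the $2l$-th power of this matrix is $\operatorname{tr}((M\Sigma M)_R)^{2l}+O(1/t)$, because only the terms with a repeated index differ. By Proposition 3.1(a) this is at most $O(1)(1-c)^{2l-2}+o(1)$, where the $O(1)$ does not depend on $l$. Taking $l$ large shows that the norm of the matrix is at most $1-c/2$ w.h.p. By Proposition 3.1(c) and (3.5), $D_R$ is again bounded below by a positive constant, and (3.6) holds.

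In both cases, (3.4) and (3.5) give $\|D_R-D'_R\|_{\rm HS}=o_{\mathbb P}(\sqrt t)$. Hence $\log\det D_R=\ell_R+o_{\mathbb P}(t)$ by Proposition 3.1(d). This proves the claim.

*Step 5: change of measure.* Let $\rho$ be the density of $\phi$, and let $D^0=D_R+W_R$, which is deterministic and diagonal. By (3.2), (3.4) and the Gaussian Poincaré inequality, the following hold up to errors $o_{\mathbb P}(t)$:
$$\log\rho(\phi)=-\tfrac12\sum_j\log(2\pi e\tau_j),\qquad \Lambda(\phi)=\tfrac14\langle m+z\tilde q,\Sigma_R(m+z\tilde q)\rangle,$$
$$\sigma_z\langle\hat y,\phi\rangle=z\langle Xv,\alpha\rangle,\qquad \langle\phi,D^0\phi\rangle=\langle m+z\tilde q,\ m^{-1}+\Sigma_Rm\rangle .$$
Adding these up, we find a set $\mathcal T$ of vectors $\phi$, of probability $1-o(1)$, on which
$$\log\rho(\phi)-\Lambda(\phi)+\tfrac12\big(\chi\sigma_z^2-2\sigma_z\langle\hat y,\phi\rangle+\langle\phi,D^0\phi\rangle\big)=\tilde\Psi(z)+\tfrac12\ell_R-\tfrac{|R|}2\log2\pi+o(t).$$
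Let $\mathbb E$ now refer to the original law of the minor. By Steps 3 and 4,
$$\begin{aligned}\tfrac12&\le\mathbb E\Big[\mathbf 1_{\mathcal A\cap\mathcal B}\int_{\mathcal T}\rho(\phi)\,e^{\frac12\langle\phi,W_R\phi\rangle-\Lambda(\phi)}\,d\phi\Big]\\ &\le e^{\tilde\Psi(z)+\ell_R/2+o(t)}\,\mathbb E\Big[\mathbf 1_{\mathcal A\cap\mathcal B}\int e^{-\frac12(\chi\sigma_z^2-2\sigma_z\langle\hat y,\phi\rangle+\langle\phi,D_R\phi\rangle)}\frac{d\phi}{(2\pi)^{|R|/2}}\Big].\end{aligned}$$
By (3.6), on $\mathcal B$ the last integral is at most $(\det D_R)^{-1/2}\le e^{-\ell_R/2+o(t)}$. Hence $\mathbb P(\mathcal A)\ge e^{-\Psi(z)-o(t)}$. ∎

## 4. Concentration along flat vectors

### 4.1. Splitting the entries

Let $(\upsilon_{ij})$ be a symmetric array of independent uniform variables on $[0,1]$, independent of $W$. For $B\ge1$ define
$$\xi_{ij}=\max\big(\min(1,tW_{ij}^2),\ \mathbf 1\{\upsilon_{ij}\le p_{ij}\}\big),\qquad \zeta_{ij}=\mathbf 1\{tW_{ij}^2>B^2\text{ or }\upsilon_{ij}\le e^{-B^2/2}p_{ij}\}.$$
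Let $U_{ij}=W_{ij}$ if $\zeta_{ij}=0$, and $U_{ij}=\mathbb E[W_{ij}|\zeta_{ij}=1]$ otherwise. Put $V=W-U$ and $\bar\xi=\xi+\mathbb E\xi$. The array $\xi$ does not depend on $B$. We have $\mathbb E\xi_{ij}\le2p_{ij}$ and $\zeta_{ij}\le\xi_{ij}$.

Assumption 1.2 gives $\mathbb E[e^{tW_{ij}^2/2};\,tW_{ij}^2>B^2]\le e^{-B^2/2}p_{ij}$. Therefore
$$\min(1,e^{-B^2/2}p_{ij})\le\mathbb P(\zeta_{ij}=1)\le2e^{-B^2/2}p_{ij},\qquad \mathbb E\big[e^{tW_{ij}^2/2}\,\big|\,\zeta_{ij}=1\big]\le1+2K .$$
It follows that $U_{ij}$ is centred, with $\mathbb EU_{ij}^2\le s_{ij}$ and $tU_{ij}^2\le CB^2\xi_{ij}$. Given $\zeta$, the $V_{ij}$ are independent and centred, with sub-Gaussian norm at most $C\zeta_{ij}/\sqrt t$.

We use two norm bounds for symmetric matrices with independent centred entries whose row variances are at most $\varsigma^2$. If the entries are Gaussian with standard deviation at most $\varsigma_*$, or bounded by $\varsigma_*$, then for each $\epsilon>0$ the expected norm is at most
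$$(2+\epsilon)\varsigma+C_\epsilon\varsigma_*\sqrt{\log n}. \tag{4.1}$$
See [BvH] for the Gaussian case and [LHY, Section 4] for the bounded case.

We also use Talagrand's comparison theorem [Ver, Section 8.6]. For a vector with independent centred coordinates of sub-Gaussian norm at most one, the supremum of its inner products with a set exceeds $C(\text{Gaussian width}+\varrho\cdot\text{radius})$ with probability at most $2e^{-\varrho^2}$.

Let $\mathfrak d$ be the largest row sum of $\zeta$. By these two results, for fixed $E$ and $\gamma\in(0,1]$, with probability at least $1-2e^{-\varrho^2}$ given $\zeta$,
$$\sup\Big\{|\langle u,V^Eu\rangle|:\ \|u\|\le1,\ \sum_{(i,j)\in E}\zeta_{ij}u_i^2u_j^2\le\gamma\Big\}\le\frac C{\sqrt t}\big(\sqrt{\mathfrak d}+\sqrt{\log n}+\varrho\sqrt\gamma\big). \tag{4.2}$$
Chernoff's bound gives
$$\mathbb P(\mathfrak d\ge\beta t)\le n\,(Ce^{-B^2/2}/\beta)^{\beta t}. \tag{4.3}$$
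Taking $\gamma=1$ in (4.2), we deduce
$$\lim_{B\to\infty}\limsup_{n\to\infty}\max_E\mathbb E\|V^E\|=0. \tag{4.4}$$

Talagrand's convex concentration inequality [BLM] applies to $U$. A convex function of $U$ that is $1$-Lipschitz for the operator norm has sub-Gaussian deviations at scale $CB/\sqrt t$.

*Proof of Lemma 3.2.* Take $B=1$. Bound $\|U\|$ by (4.1) and convex concentration. Bound $\|V\|$ by (4.2) and (4.3), with $\gamma=1$, $\varrho^2=(L+1)t$ and $\beta$ large. ∎

**Lemma 4.1.** *If $F_1,\dots,F_n$ are convex and $C$-Lipschitz for the operator norm, then $\mathbb E\max_j|F_j(W)-\mathbb EF_j(W)|\to0$.*

*Proof.* For $U$ in place of $W$, the expectation is $O(B\sqrt{\log n/t})$. Replacing $U$ by $W$ adds at most $2C\,\mathbb E\|V\|$. Conclude with (4.4). ∎

### 4.2. A self-normalised inequality

**Lemma 4.2.** *Let $\omega=(\omega_k)$ be a finite family of independent bounded variables, and suppose that $\mathbb P(\omega\in\mathcal A)\ge1/2$. Let $\mathcal E$ be the event that some vector $\alpha$ satisfies*
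$$\sum_k\alpha_k^2(\omega_k^2+\mathbb E\omega_k^2)\le\vartheta^2\qquad\text{and}\qquad\langle\alpha,\omega-\omega''\rangle\ge\varepsilon\ \text{ for all }\omega''\in\mathcal A.$$
*Then $\mathbb P(\mathcal E)\le4e^{-c\varepsilon^2/\vartheta^2}$.*

*Proof.* Let $\omega'$ be an independent copy of $\omega$. Fix $\omega$ in $\mathcal E$, with witness $\alpha$. By Markov's inequality, with probability at least $1/4$ we have both $\omega'\in\mathcal A$ and $\sum\alpha_k^2(\omega_k-\omega'_k)^2\le10\vartheta^2$. Let $\mathcal E'$ be the joint event that such an $\alpha$ exists and $\omega'\in\mathcal A$. Then $\mathbb P(\mathcal E')\ge\mathbb P(\mathcal E)/4$.

Condition on the unordered pairs $\{\omega_k,\omega'_k\}$. Then $\omega$ is encoded by a uniform sign vector $\epsilon$, and $\omega'$ by $-\epsilon$. Let $\mathcal A_0$ be the set of sign vectors that encode a point of $\mathcal A$. Let $\mathcal B_0$ be the set of sign vectors at Euclidean distance at least $\varepsilon/(2\vartheta)$ from the convex hull of $\mathcal A_0$.

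On $\mathcal E'$ we have $\epsilon\in\mathcal B_0$ and $-\epsilon\in\mathcal A_0$. The conditional probability of $\mathcal E'$ is therefore at most $(\mathbb P(\mathcal A_0)\mathbb P(\mathcal B_0))^{1/2}$. By Talagrand's inequality on the cube [Tal], this is at most $e^{-c\varepsilon^2/\vartheta^2}$. ∎

**Proposition 4.3.** *For all $\varepsilon,L>0$ there is $\gamma>0$ such that the following holds for $n$ large. Let $E\subset[n]^2$ be symmetric, and let $f$ be a deterministic function from the unit ball to $[-\infty,\infty)$. If $\sup_u\{\langle u,W^Eu\rangle+f(u)\}\le0$ with probability at least $3/4$, then*
$$\mathbb P\Big(\exists u:\ \langle u,W^Eu\rangle+f(u)\ge\varepsilon,\ \ \sum_{(i,j)\in E}\bar\xi_{ij}u_i^2u_j^2\le\gamma\Big)\le e^{-Lt}.$$

*Proof.* Choose $\beta$ small, then $B$ large, then $\gamma$ small.

By (4.4), $\|V^E\|\le\varepsilon/3$ with probability at least $3/4$. Hence the set
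$$\mathcal A=\Big\{U:\ \sup_u\big(\langle u,U^Eu\rangle+f(u)\big)\le\varepsilon/3\Big\}$$
has probability at least $1/2$.

By (4.2) and (4.3), outside an event of probability $3e^{-(L+1)t}$, every $u$ as in the statement has $|\langle u,V^Eu\rangle|\le\varepsilon/3$. Such a $u$ then satisfies $\langle u,(U-U'')^Eu\rangle\ge\varepsilon/3$ for all $U''\in\mathcal A$.

Apply Lemma 4.2 with $\alpha_{ij}=(2-\mathbf 1_{i=j})u_iu_j\mathbf 1_E(i,j)$ for $i\le j$, and with $\vartheta^2=CB^2\gamma/t$. ∎

## 5. Localisation on $O(t)$ rows

### 5.1. A small family of sets

The next lemma shows that every unit vector is flat off one set from a small deterministic family.

**Lemma 5.1.** *For all $\gamma,\varepsilon\in(0,1)$ and $L>0$ there is $N$ with the following property. For $n$ large there is a deterministic family $\mathcal R$ of at most $e^{\varepsilon t}$ subsets of $[n]$, each of size at most $Nt$, such that with probability at least $1-e^{-Lt}$, every unit vector $\psi$ admits an $R\in\mathcal R$ with*
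$$\sum_{j\notin R}\ \sum_{i:\ i\notin R\text{ or }|\psi_i|\le t^{-1/3}}\bar\xi_{ij}\psi_i^2\psi_j^2\le\gamma .$$

*Proof.* Choose an integer $k\ge192/\gamma^2$ so large that $r=k\gamma/8$ satisfies $r\geq3$ and $(r-2)\varepsilon/8\ge L+2$. Then choose $\rho\in(0,1/e)$ with $6kK\rho\le\varepsilon/4$.

*Construction of $\mathcal R$.* For a set $F$ with $|F|\le3k$, put $\nu_j=\sum_{i\in F}\mathbb E\xi_{ij}$, so that $\sum_j\nu_j\le6kKt$. For $\Theta\subset\{j:0<\nu_j\le\rho\}$ put $\omega(\Theta)=\sum_{j\in\Theta}\log(1/\nu_j)$, which is at least $|\Theta|$. We have
$$\sum_\Theta e^{-2\omega(\Theta)}=\prod_{j:\,\nu_j\le\rho}(1+\nu_j^2)\le e^{\varepsilon t/4}. \tag{5.1}$$
So at most $e^{\varepsilon t/2}$ sets $\Theta$ satisfy $\omega(\Theta)\le\varepsilon t/8$. Let $\mathcal R$ consist of all sets
$$F\cup F'\cup\{j:\nu_j>\rho\}\cup\Theta,\qquad |F|\le3k,\quad|F'|\le k,\quad\omega(\Theta)\le\varepsilon t/8 .$$
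These sets have size $O(t)$. Their number is at most $(n+1)^{4k}e^{\varepsilon t/2}\le e^{\varepsilon t}$.

*The good event.* Let
$$\Theta_F=\Big\{j\notin F:\ \nu_j\le\rho,\ \sum_{i\in F}\xi_{ij}\ge r\Big\}.$$
The events $\{j\in\Theta_F\}$ are independent. By Chernoff's bound they have probability at most $\nu_j^r$. Hence $\mathbb Ee^{(r-2)\omega(\Theta_F)}$ is bounded by the product in (5.1). By Markov's inequality and a union bound, with probability at least $1-e^{-Lt}$ we have $\omega(\Theta_F)\le\varepsilon t/8$ for every $F$. We work on this event.

*Choice of $R$.* Given $\psi$, let $F'=\{i:\psi_i^2>1/k\}$ and $d_j=\sum_{i\notin F'}\bar\xi_{ij}\psi_i^2\le2$. Form a random set $F$ by including each $i\notin F'$ independently with probability $k\psi_i^2$. Let
$$R=F\cup F'\cup\{j:\nu_j>\rho\}\cup\Theta_F.$$
The sum $\sum_{i\in F}\bar\xi_{ij}$ has mean $kd_j$ and variance at most $2kd_j$. If $d_j\ge\gamma/2$, it is therefore at least $2r$ except with probability $16/(k\gamma)$. Whenever it is at least $2r$, we have $j\in R$.

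By Markov's inequality, some choice of $F$ satisfies both $|F|\le3k$ and
$$\sum_{j\notin R,\ d_j\ge\gamma/2}\psi_j^2\le\frac{48}{k\gamma}\le\frac\gamma4 .$$
For this choice, $R\in\mathcal R$ and $\sum_{j\notin R}d_j\psi_j^2\le\gamma$. For $n$ large, every index $i$ in the statement lies outside $F'$, so the lemma follows. ∎

### 5.2. The reduced inequality

**Proposition 5.2.** *For all $\varepsilon\in(0,1)$ and $L>0$ there is $N$ with the following property. For $n$ large there is a deterministic set $\mathcal U$ of at most $e^{Nt}$ triples $(v,R,w)$, among which at most $e^{2\varepsilon t}$ different pairs $(v,R)$ occur. Each triple satisfies*
$$|\operatorname{supp}v|\le t^{4/5},\qquad R\cap\operatorname{supp}v=\emptyset,\qquad |R|\le Nt,$$
$$w\in\mathbb R^R,\qquad\|w\|_\infty\le t^{-2/5},\qquad\|v\|^2+\|w\|^2\le1 .$$
*Outside an event of probability $e^{-Lt}$, the inequality $\lambda_X\ge x+\delta$ implies that some triple in $\mathcal U$ satisfies*
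$$T_{v,R}-x\|v\|^2+2\langle Xv,w\rangle-\langle w,D_Rw\rangle\ge\delta/2. \tag{5.2}$$

*Proof.* By Lemma 3.2 we may restrict to the event $\|X\|+|x|\le C_0$, at the price of a probability $e^{-(L+1)t}$. Let $\beta=\delta/(16C_0)$ and $l_*=\lceil\beta^{-2}\rceil$.

*Step 1: nested families.* Start from $\mathcal R_0=\{\emptyset\}$ and $N_0'=1$. Suppose that $\mathcal R_l$ has been constructed and consists of sets of size at most $N'_lt$.

For $\bar R\in\mathcal R_l$, call *grid vectors* the vectors of the unit ball that are supported on $\bar R$ and have coordinates in $\beta(N'_lt)^{-1/2}\mathbb Z$. There are at most $(C/\beta)^{N'_lt}$ of them.

Let $\gamma_l$ be given by Proposition 4.3 with parameters $\delta/8$ and $L_l=L+2+N'_l\log(C/\beta)$. Let $\mathcal R'_l$ be given by Lemma 5.1 with parameters $\gamma_l/2$, $\varepsilon/l_*$ and $L+1$. Let $\mathcal R_{l+1}$ consist of the unions of a member of $\mathcal R_l$ and a member of $\mathcal R_l'$.

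Split each grid vector as $u=v+w$, where $v$ retains the coordinates larger than $t^{-2/5}$ in modulus. Put $S=\operatorname{supp}v$ and $R=\bar R\setminus S$. Let $\mathcal U$ be the set of triples obtained in this way for $l<l_*$. For a given $\bar R$ there are only $\exp(O(t^{4/5}\log t))$ possible vectors $v$. The counting claims follow.

*Step 2: splitting the eigenvector.* Suppose that $\lambda_X\ge x+\delta$, and let $\psi$ be a unit top eigenvector. Outside the exceptional events of Lemma 5.1, we obtain sets $\bar R_0\subset\dots\subset\bar R_{l_*}$, where $\bar R_{l+1}$ is the union of $\bar R_l$ and the member of $\mathcal R_l'$ associated with $\psi$. For some $l<l_*$, the restriction of $\psi$ to $\bar R_{l+1}\setminus\bar R_l$ has norm at most $\beta$.

Let $u=v+w$ be the grid vector obtained by rounding $\psi$ towards zero on $\bar R_l$. Let $\psi'$ be the restriction of $\psi$ to $J=[n]\setminus\bar R_{l+1}$. Then $\|\psi-u-\psi'\|\le2\beta$, so
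$$\langle u+\psi',(X-x)(u+\psi')\rangle\ge3\delta/4. \tag{5.3}$$
Let $E$ be the set of pairs $(i,j)$ with $i,j\notin S$ and with at least one index in $J$. On $R$ we have $|\psi_i|\le t^{-1/3}$. Lemma 5.1 therefore gives
$$\sum_{(i,j)\in E}\bar\xi_{ij}(u+\psi')_i^2(u+\psi')_j^2\le\gamma_l. \tag{5.4}$$

*Step 3: replacing the entries in $E$.* Now fix $l$, $\bar R_l$, $\bar R_{l+1}$ and $u$ deterministically. Condition on the entries outside $E$. These determine $Xv$, and we assume that $\|Xv\|\le C_0$.

Let $\mathbf y=(Xu)_J$, which is independent of $W_J$. By (3.1), $x-X_J\ge D_J$. So w.h.p., for all $\psi'$ supported on $J$,
$$\langle u+\psi',(X-x)(u+\psi')\rangle\le\langle u,(X-x)u\rangle+\langle\mathbf y,D_J^{-1}\mathbf y\rangle .$$
The variables $(Ww)_j$, $j\in J$, are independent and centred. Their variances are at most $K/t$, and their fourth moments sum to $O(1/t)$. By Proposition 3.1(b) and Chebyshev's inequality, the right side above equals $\Phi+o_{\mathbb P}(1)$, where
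$$\Phi=\langle u,(X-x)u\rangle+\sum_{j\in J}m_j\Big((Xv)_j^2+\sum_{i\in R}s_{ij}w_i^2\Big).$$
The quantity $\Phi$ depends only on the entries outside $E$.

We may thus apply Proposition 4.3 conditionally, with
$$f(\tilde u)=\langle\tilde u,(X-W^E-x)\tilde u\rangle-\Phi-\delta/8$$
when $\tilde u-u$ is supported on $J$, and $f=-\infty$ otherwise. It shows that, except with probability $e^{-L_lt}$, the existence of a $\psi'$ satisfying (5.3) and (5.4) forces $\Phi\ge\delta/2$. Our choice of $L_l$ allows a union bound over $l$, the two sets and $u$.

Finally, we enlarge the ranges of $j$ in $\Phi$: to $j\notin S\cup R$ in the first sum, and to $j\notin R$ in the second. By (3.1), the result is the left side of (5.2). ∎

## 6. Large deviation upper bound

We prove (1.2). We may assume that $\delta<1$. Apply Proposition 5.2 with $\varepsilon=\delta/4$, and restrict to $\|X\|\le C_L$. Since $I_N$ is non-increasing in $N$, it is enough to treat the $N$ given by that proposition. When (5.2) holds for some triple, let $(v,R,w)$ be the first such triple in a fixed order.

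### 6.1. Partition of the event

For each $R$, consider the $\lceil\sqrt t\rceil$ eigenvectors of $t\Sigma_R$ whose eigenvalues are largest in modulus. We partition the outcomes according to three data:

- the pair $(v,R)$;
- the number $\kappa\in(\delta/8)\mathbb Z$ such that $T_{v,R}\in[\kappa,\kappa+\delta/8)$;
- the coordinates of $w^2$ along these eigenvectors, rounded to precision $1/t$.

There are at most $e^{\delta t/2+o(t)}$ classes.

Fix a class of probability $e^{-H}$ with $H\le Lt$. Let $Q$ be $\mathbb P$ conditioned on this class, so that $H(Q|\mathbb P)=H$. It suffices to prove that
$$I_N(x)\le H+o(t). \tag{6.1}$$
Under $Q$, the pair $(v,R)$ and the number $\kappa$ are deterministic, while $w$ is random. For $j\in R$ set
$$q_j=\mathbb E_Qw_j^2,\qquad y_j=(\mathbb E_QY_j^2)^{1/2},\qquad a_j=\mathbb E_Q[w_jY_j]/y_j,\qquad b_j=q_j-a_j^2,$$
with the convention $0/0=0$. Let $\mathcal C$ and $\Psi$ be defined from these data.

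We have $\|t\Sigma_R\|_{\rm HS}=O(t)$, so the remaining eigenvalues of $t\Sigma_R$ are $O(t^{3/4})$. Since $\|w^2\|^2\le t^{-4/5}$, our rounding gives
$$\mathbb E_Q\langle w^2,\Sigma w^2\rangle=\langle q,\Sigma q\rangle+o(1/t). \tag{6.2}$$
Only $O(t^{2/3})$ indices $j\in R$ have $Y_j\ne(Xv)_j$. Since $\|w\|_\infty\le t^{-2/5}$, it follows that $\mathbb E_Q\langle Xv,w\rangle=\langle a,y\rangle+o(1)$. Taking expectations in (5.2), we get
$$\mathbb E_Q\langle w,W_Rw\rangle-\langle q,\Sigma_Rm\rangle\ge x\|v\|^2-\kappa-2\langle a,y\rangle+\sum_j\frac{q_j}{m_j}+\frac{3\delta}8-o(1). \tag{6.3}$$

Let $\mathcal F$ be generated by the rows in $S$. Under $\mathbb P$ these rows split into the independent blocks of Section 3.2. By superadditivity of relative entropy and the Donsker–Varadhan inequality, their relative entropy is at least $\mathcal C$. The chain rule then yields
$$H\ge\mathcal C+H_1,\qquad H_1:=\mathbb E_QH\big(Q(W_R\in\cdot\,|\mathcal F)\,\big|\,\mathbb P(W_R\in\cdot)\big). \tag{6.4}$$

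### 6.2. A Gaussian channel

**Lemma 6.1.** *For each fixed $Z$ and all $z\le Zt$, we have $H_1\ge\Psi(z)+z\delta/8-o(t)$.*

*Proof.* The block $W_R$ has $O(t^2)$ entries. By Marton's transportation inequality [BLM, Chapter 8], we can couple $X\sim Q$ with a block $W_R'$ having the original law, so that the expected number of differing entries is $O(t^{3/2})$.

The entries larger than $t^{-1/3}$ in modulus have an expected sum of squares $O(1)$ under both laws. For $Q$ this follows from the Donsker–Varadhan inequality, applied to $\frac t2\sum_{j\le k}W_{jk}^2\mathbf 1\{|W_{jk}|>t^{-1/3}\}$. Therefore
$$\mathbb E\|W_R-W'_R\|_{\rm HS}^2=O(t^{5/6}). \tag{6.5}$$

Let $D_R'$ be $D_R$ with $W'_R$ in place of $W_R$. Put $\Gamma=(D_R')^{-1}$ if the spectrum of $D_R'$ lies in the interval $[c,C]$ of Proposition 3.1(b), and $\Gamma=\mathrm{Id}$ otherwise. By Proposition 3.1,
$$\mathbb E\sum_j|\Gamma_{jj}-m_j|=o(t),\qquad\mathbb E\log\det\Gamma=-\ell_R+o(t). \tag{6.6}$$
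On the event $\Gamma=(D_R')^{-1}$ we have $\operatorname{tr}(D_R'\Gamma)=|R|$. Combining this with (6.5) and (6.6), we obtain
$$\mathbb E\operatorname{tr}(W_R\Gamma)=\langle m,\Sigma_Rm\rangle+o(t). \tag{6.7}$$

Given $(X,W'_R)$, let $\phi$ be Gaussian with mean $\sqrt z\,w$ and covariance $\Gamma$. Apply the Donsker–Varadhan inequality conditionally on $(\mathcal F,\phi)$, and then the chain rule. This gives
$$H_1\ge\mathbb E\big[\tfrac12\langle\phi,W_R\phi\rangle-\Lambda(\phi)\big]-\mathsf I(W_R;\phi\,|\,\mathcal F), \tag{6.8}$$
where $\mathsf I$ denotes mutual information. We estimate the three terms in turn.

First, by (6.7),
$$\mathbb E\langle\phi,W_R\phi\rangle=z\,\mathbb E_Q\langle w,W_Rw\rangle+\langle m,\Sigma_Rm\rangle+o(t).$$

Second, since $\|\sqrt z\,w\|_\infty=O(t^{1/10})$, the error term in (3.2) has mean $o(t)$. The conditional expectation of $\phi_j^2\phi_k^2$ is
$$(zw_j^2+\Gamma_{jj})(zw_k^2+\Gamma_{kk})+2\Gamma_{jk}^2+4zw_jw_k\Gamma_{jk}.$$
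Summed against $s_{jk}\le K/t$, the last two terms contribute $O(\sqrt t)$. By (6.2) and (6.6),
$$\mathbb E\Lambda(\phi)=\tfrac14\langle m+zq,\Sigma_R(m+zq)\rangle+o(t).$$

Third, $Y_j$ is $\mathcal F$-measurable and $\mathbb E(\phi_j-\sqrt z\,a_jY_j/y_j)^2=zb_j+\mathbb E\Gamma_{jj}$. So the differential entropy of $\phi$ given $\mathcal F$ is at most $\frac12\sum_j\log(2\pi e(zb_j+\mathbb E\Gamma_{jj}))$. Its differential entropy given $(\mathcal F,W_R)$ is at least that given $(X,W_R')$, namely $\frac12\mathbb E\log\det(2\pi e\Gamma)$. By (6.6),
$$\mathsf I(W_R;\phi\,|\,\mathcal F)\le\tfrac12\sum_j\log(1+zb_j/m_j)+\tfrac14\langle m,\Sigma_Rm\rangle+o(t).$$

When these three estimates are inserted in (6.8), the terms $\langle m,\Sigma_Rm\rangle$ cancel. We are left with
$$H_1\ge\frac z2\big(\mathbb E_Q\langle w,W_Rw\rangle-\langle q,\Sigma_Rm\rangle\big)-\frac12\sum_j\log\Big(1+\frac{zb_j}{m_j}\Big)-\frac{z^2}4\langle q,\Sigma q\rangle-o(t).$$
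The lemma now follows from (6.3). ∎

### 6.3. Proof of the upper bound

Let $\varphi(z)=\frac1{2z}\sum_j\log(1+zb_j/m_j)\ge0$. The function $\Psi(z)/z+\varphi(z)$ is non-increasing. By concavity of the logarithm,
$$\varphi(Zt)\le\frac N{2Z}\log(1+CZ/N).$$
Choose $Z$ so large that this bound and $(L+1)/Z$ are both at most $\delta/32$.

Lemma 6.1 and $H_1\le Lt$ then give $\Psi(Zt)/(Zt)\le-3\delta/32$. Hence $\Psi<0$ on $[Zt,\infty)$. Together with (6.4) and Lemma 6.1, this proves
$$\mathcal C+\sup_{z\ge0}\Psi(z)\le H+o(t).$$

It remains to make the configuration admissible. Replacing $a_j$ by $|a_j|$ only decreases $\Psi$. By (5.2) and $\|X\|\le C_L$, the number $\nu^2=\|v\|^2+\sum q_j$ is bounded below by a positive constant. Divide $v,y,a$ by $\nu$, and divide $b,\kappa$ by $\nu^2$. This leaves $\mathcal C$ and $\sup\Psi$ unchanged, and it makes $\max q_j=O(t^{-4/5})$. The resulting configuration is $N$-admissible.

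This proves (6.1). Summing over the classes gives (1.2), which completes the proof of Theorem 1.4. ∎

## 7. Sparse matrices and random graphs

*Proof of Theorem 1.6.* For the lower bound, take $R=\emptyset$ and $\kappa=x$ in (1.3). For this configuration $\Psi=0$.

For the upper bound, let $w$ occur in $\mathcal U$ and fix $Z$. By (3.2) and $\max s_{ij}=o(1/t)$, we have $\Lambda(\sqrt{Zt}\,w)=o(t)$. Hence
$$\mathbb P(\langle w,Ww\rangle\ge\delta/4)\le e^{-Z\delta t/8+o(t)}.$$
For $Z$ large this allows a union bound over $\mathcal U$. Outside the resulting event,
$$2\langle Xv,w\rangle-\langle w,D_Rw\rangle\le2\langle Xv,w\rangle-\langle w,M^{-1}w\rangle+\frac\delta4\le\sum_{j\in R}m_j(Xv)_j^2+\frac\delta4 .$$
So (5.2) implies $T_{v,\emptyset}\ge x\|v\|^2+\delta/4$. In particular $v\ne0$ and $T_{v/\|v\|,\emptyset}\ge x+\delta/4$. A union bound over the at most $e^{2\varepsilon t}$ vectors $v$ ends the proof. ∎

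*Proof of Theorem 1.7.* Assumption 1.2 holds with $t=d$ and $K=3$, and Theorem 1.6 applies. Here $x\ge\delta$, because $\operatorname{tr}X=0$.

*Lower bound.* Suppose that $\mathcal I(x)\le L$ is attained at the vertex $i$. Then $\sum_jP_{ij}/d$ is bounded below and the optimal $\theta$ is bounded, both in terms of $\delta$ and $L$.

Change $P_{ij}$ into $P_{ij}e^{\theta'm_j}$ for all $j$, where $\theta'$ is slightly larger than the optimal value. Let $v$ be the $i$-th coordinate vector. Under the new law, $T_{v,\emptyset}=\mathcal L_i'(\theta')+o_{\mathbb P}(1)$, which exceeds $x$ w.h.p. The relative entropy of the new law is $d(\theta'\mathcal L_i'(\theta')-\mathcal L_i(\theta'))+o(d)$. By (1.4), $\pi(x)\ge e^{-d\,\mathcal I(x)-o(d)}$.

*Upper bound.* We claim that, uniformly over unit vectors $v$ and bounded $\theta\ge0$,
$$\frac1d\log\mathbb Ee^{\theta d\,T_{v,\emptyset}}\le\sum_i\mathcal L_i(\theta v_i^2)+o(1). \tag{7.1}$$
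For $P<1/2$, the log-Laplace transform of a centred Bernoulli$(P)$ variable is at most $\lambda^2/(4\log\frac{1-P}P)$ (see [KS]). Thus $\langle v,Xv\rangle$ contributes $o(1)$ to (7.1).

For $j\notin\operatorname{supp}v$, let $g$ be a standard Gaussian variable, and set
$$f(g)=\sum_i\log\mathbb E_Xe^{\sqrt{2\theta dm_j}\,gv_iX_{ij}},\qquad F(g)=\sum_i\big(\mathbb E_Xe^{\sqrt{2\theta dm_j}\,gv_iX_{ij}}-1\big).$$
Then $\mathbb Ee^{\theta dm_j(Xv)_j^2}=\mathbb E_ge^{f(g)}$. Writing $\pi_j=\sum_iv_i^2P_{ij}$, we have
$$0\le f(g)\le o(1)g^2,\qquad f(g)\le F(g)\le O(\pi_j)\,g^2e^{O(|g|)}.$$
Since $e^f\le1+F+F^2e^f$,
$$\log\mathbb E_ge^{f(g)}\le\mathbb E_gF+O(\pi_j^2)\le\sum_iP_{ij}(e^{\theta m_jv_i^2}-1)+O\Big(\sum_iv_i^2P_{ij}^2\Big).$$
The error terms sum over $j$ to $o(d)$. This proves (7.1).

Let $I=\min(\mathcal I(x),L)$, and assume that $I>0$. Then $\mathcal L_i'(0)<x$ for all $i$. Increase $\theta$ from zero until either $\sum_iv_i^2\mathcal L_i'(\theta v_i^2)=x$ or $\theta=4I/\delta$. Write $\theta_i=\theta v_i^2$.

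In the first case,
$$\theta x-\sum_i\mathcal L_i(\theta_i)=\sum_i\big(\theta_i\mathcal L_i'(\theta_i)-\mathcal L_i(\theta_i)\big).$$
All the terms on the right are non-negative. Some $i$ has $\mathcal L_i'(\theta_i)\ge x$, and its term is at least $\mathcal I(x)$. In the second case, $\sum_i\mathcal L_i(\theta_i)\le\theta x$ and $\theta\delta/4=I$.

In both cases, (7.1) and Chernoff's bound give $\pi(x+\delta/4)\le e^{-dI+o(d)}$. As $\delta$ is arbitrary, the two bounds follow from Theorem 1.6.

*The regular case.* If all expected degrees equal $d$, the row sums of $\Sigma$ are $1-o(1)$. Then $r_n\le2+o(1)$ by (4.1). Comparing (1.1) with the scalar equation through monotone iteration gives $m_j=m_{\rm sc}(x)+o(1)$. Hence $\mathcal I(x)\to h(x/m_{\rm sc}(x))$. This limit is continuous in $x>2$, so the last assertion follows. ∎

## 8. The isotropic law

We now prove Proposition 3.1. By Lemmas 3.2 and 4.1, the event $\Omega=\{\lambda_X\le x-3\delta/4,\ \|X\|\le C\}$ holds w.h.p.

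Let $x'\in\{x,x-\delta/2\}$ and $G(x')=(x'-X)^{-1}$. On $\Omega$, for every unit vector $f$,
$$\langle f,G(x')f\rangle=\sup_{\|w\|\le4/\delta}\big\{2\langle f,w\rangle-\langle w,(x'-X)w\rangle\big\}.$$
The right side is a convex Lipschitz function of $W$. Put $\bar m_j(x')=\mathbb E[G_{jj}(x')\mathbf 1_\Omega]$, which lies in $[c,C]$. By Lemma 4.1,
$$\max_j|G_{jj}(x')-\bar m_j(x')|=o_{\mathbb P}(1),\qquad\langle f,G(x')f\rangle=\mathbb E[\langle f,G(x')f\rangle\mathbf 1_\Omega]+o_{\mathbb P}(1). \tag{8.1}$$

### 8.1. A conditional Schwinger–Dyson equation

Fix $J\subset[n]$, possibly empty, and let $E$ be the complement of $J\times J$. Write $\mathbb E'$ for the expectation given $W_J$, and $\bar G=\mathbb E'[G(x')\mathbf 1_\Omega]$.

**Lemma 8.1.** *Uniformly in $J$,*
$$\big\|\big(x'-A-W^{J\times J}-\operatorname{diag}(\Sigma^E\bar m(x'))\big)\bar G-\mathrm{Id}\big\|=o_{\mathbb P}(1).$$

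*Proof.* In this proof $G=(x'+\mathrm i\eta-X)^{-1}$ with $\eta>0$, and implicit constants depend on $\eta$. Let $f,f'$ be unit vectors that may depend on $W_J$.

For $(i,j)\in E$, write $W_{ij}\Pi$ for the contribution of the entry $W_{ij}$ to $X$. Let $G^\circ$ be the resolvent with this entry set to zero. Put
$$\mathsf n=|(Gf')_i|+|(Gf')_j|,\qquad \mathsf n^\circ=|(G^\circ f')_i|+|(G^\circ f')_j|.$$
We have
$$G=G^\circ+W_{ij}G^\circ\Pi G^\circ+W_{ij}^2\,G\Pi G^\circ\Pi G^\circ .$$
The resolvent identity also gives $(G\Pi Gf')_j=(G^\circ\Pi G^\circ f')_j+O(|W_{ij}|\mathsf n^\circ)$. Since $G^\circ$ is independent of $W_{ij}$,
$$\mathbb E'[W_{ij}(Gf')_j]=s_{ij}\,\mathbb E'(G\Pi Gf')_j+O\big(p_{ij}t^{-3/2}\,\mathbb E'\mathsf n^\circ\big).$$
We have $\mathsf n^\circ=O(\mathsf n)$ on the event $|W_{ij}|\le1$. This event is independent of $\mathsf n^\circ$ and has probability at least $1/2$. Hence $\mathbb E'\mathsf n^\circ=O(\mathbb E'\mathsf n)$.

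Multiply by $f_i$ and sum over $E$. The row sums of $(p_{ij})$ are at most $Kt$, so by Schur's test the total error is $O(t^{-1/2})$. Next,
$$(G\Pi Gf')_j=G_{jj}(Gf')_i+\mathbf 1_{i\ne j}G_{ji}(Gf')_j .$$
The second term contributes $O(t^{-1/2})$, because $\sum_js_{ij}|G_{ij}|=O(t^{-1/2})$. We have shown that
$$\Big\|\mathbb E'[W^EG]-\mathbb E'\Big[\operatorname{diag}\Big(\sum_{j:(i,j)\in E}s_{ij}G_{jj}\Big)G\Big]\Big\|=O(t^{-1/2}).$$
Insert this in the identity $(x'+\mathrm i\eta-X)G=\mathrm{Id}$, and let $\eta=\eta_n\to0$ slowly enough. On $\Omega$ we have $\|G-G(x')\|\le C\eta$, and $\|G\|\le1/\eta$ always. The lemma follows from (8.1). ∎

### 8.2. Proof of Proposition 3.1

*(a)* Take $J=\emptyset$ in Lemma 8.1. The diagonal entries give
$$\big(x'-A_{ii}-(\Sigma\bar m(x'))_i\big)\,\bar m_i(x')=1+o(1).$$
Let $m^+=\bar m(x-\delta/2)$, which is at least $\bar m(x)$. Define $\Phi(f)_i=1/(x-A_{ii}-(\Sigma f)_i)$. On the set $\{0\le f\le m^+\}$, the map $\Phi$ is positive, monotone and convex. Moreover
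$$\Phi(m^+)\le m^+-c,\qquad \Phi(\bar m(x))=\bar m(x)+o(1).$$
Iterating $\Phi$ from $0$ produces the smallest positive solution $m$ of (1.1). It satisfies $c\le m\le m^+-c$.

By convexity,
$$M^2\Sigma(m^+-m)\le\Phi(m^+)-m\le(1-c)(m^+-m).$$
Hence the non-negative matrix $M^2\Sigma$ has spectral radius at most $1-c$. The symmetric matrix $M\Sigma M$ is similar to it, which gives the norm bound.

We also show that $\|\bar m(x)-m\|_\infty=o(1)$. Let $(f,f')$ be the pair $(m,\bar m(x))$, in either order. Let $\theta\in[0,1]$ be minimal such that $f\le(1-\theta)f'+\theta m^+$. If $\theta>0$, equality holds at some coordinate $i$. Then
$$f_i\le\Phi(f)_i+o(1)\le(1-\theta)\Phi(f')_i+\theta\Phi(m^+)_i+o(1)\le f_i-c\theta+o(1).$$
Thus $\theta=o(1)$, as required.

*(b)* Lemma 8.1 with $J=\emptyset$ and $x'=x$ now gives $\|\mathbb E[G(x)\mathbf 1_\Omega]-M\|=o(1)$. By (8.1) and polarisation,
$$\langle f,G(x)f'\rangle\mathbf 1_\Omega=\langle f,Mf'\rangle+o_{\mathbb P}(1).$$
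By boundedness, the same holds for $\langle f,\bar Gf'\rangle$, for every $J$.

The matrix that multiplies $\bar G$ in Lemma 8.1 is block diagonal. By (1.1), its block on $J$ is $D_J+o(1)$. Hence $\|D_J\bar G_J-\mathrm{Id}\|=o_{\mathbb P}(1)$. W.h.p. the spectrum of $\bar G_J$ lies in $[c,C]$. Both assertions follow.

*(c)* The quantity $\mu(\mathcal Q,D)$ is the positive part of the top eigenvalue of $(1\oplus D)^{-1}\mathcal Q$. Up to an error $\epsilon$ in operator norm, $\mathcal Q$ has rank $O(\epsilon^{-2})$. For a form of bounded rank, $\mu$ is a uniformly continuous function of the compression of $(1\oplus D)^{-1}$ to the range of the form. Apply (b), and then let $\epsilon\to0$.

*(d)* Label the points of $R$ as $1,\dots,|R|$. Let $\log_*$ be the logarithm composed with the projection onto $[c,C]$, and set $f_k=\operatorname{tr}\log_*D_{[k]}$.

Deleting the last row and column of $D_{[k]}$ leaves $D_{[k-1]}+\operatorname{diag}(s_{jk}m_k)_{j<k}$. The added diagonal matrix has trace $O(1)$ and norm $O(1/t)$. By interlacing, $|f_k-f_{k-1}|\le C$ deterministically. By (b) and the Schur complement formula, w.h.p.
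$$f_k-f_{k-1}=\sum_{j<k}s_{jk}m_k(D_{[k-1]}^{-1})_{jj}-\log(D_{[k]}^{-1})_{kk}+O(1/t).$$
By (b) again, this equals $m_k\sum_{j<k}s_{jk}m_j-\log m_k+o_{\mathbb P}(1)$. Since the increments are bounded, the error tends to zero in $L^1$, uniformly in $k$. Summing over $k$ gives $f_{|R|}=\ell_R+o_{\mathbb P}(t)$. Finally, $f_{|R|}=\log\det D_R$ w.h.p. ∎
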